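\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Gd}{\check G}
\newcommand{\Td}{\check T}
\newcommand{\gd}{\check{\mathfrak g}}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\fX}{\mathfrak X}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\kk}{\Bbbk}

\begin{document}

\title[Hall polynomials]{Hall polynomials and the Hodge cohomology of polygon spaces}
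\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hall-Littlewood polynomials and Hall polynomials of arbitrary type count points of varieties attached to the affine Grassmannian. We compute the homology of these varieties, with its weights, in terms of twisted differential forms for the Langlands dual group. In particular, the equivariant Borel-Moore homology of the variety of polygons in the affine building is the twisted Hodge cohomology of the moduli stack of Hermitian polygons with the same side lengths. Hence every Hall polynomial is, up to an explicit factor, a twisted $\chi_y$-genus. We deduce a nonvanishing criterion, a formula for the leading term at $q=1$ and a reciprocity law.
\end{abstract}

\maketitle

\section{Introduction}
The Hall-Littlewood polynomials $P_\lambda$ interpolate between the Weyl characters and the monomial symmetric functions. In type $A_n$ their structure constants are, up to normalization, the polynomials by which Hall counted subgroups of finite abelian $p$-groups \cite{Mac1}. For a split semisimple group $G$ of arbitrary type the $P_\lambda$ are Macdonald's spherical functions \cite{Mac2}, and the structure constants count triangles in the affine building of $G$.

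The expansion
$$P_\lambda=\sum_\mu q^{-\langle\lambda+\mu,\rho\rangle}L_{\lambda,\mu}(q)\,x^\mu$$
is described by Macdonald's tableau formula in type $A_n$, and by the gallery formulas of Schwer \cite{S} and Gaussent-Littelmann \cite{GL} in general. Klostermann \cite{Kl} showed that the Gaussent-Littelmann formula specializes to Macdonald's term by term. All these formulas count the points of a variety $Z_{\lambda,\mu}$, the intersection of two orbits in the affine Grassmannian. In the same way the Hall polynomial $h_\bl(q)$ of a tuple $\bl=(\lambda_1,\dots,\lambda_n)$ counts the points of the variety $\cP_\bl$ of closed polygons with side lengths $\lambda_a$.

A point count is an alternating sum over homology groups, so one may ask for the groups themselves. The top ones are given by the geometric Satake correspondence: they are the weight space $(V_\lambda)_\mu$ and the invariants in $V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n}$ for the dual group $\Gd$ \cite{MV}, \cite{H}. Here we determine the homology in all degrees, equivariantly in the case of $\cP_\bl$.

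Write $\cH^m$ for Borel-Moore homology in the $m$th degree below the top, and $\gr_w$ for the part of weight $w$. Let $Y_\lambda$ be the flag variety of $\Gd$ with the ample line bundle $\cL_\lambda$ whose sections form $V_\lambda$. In the first part of the article we prove
$$\gr_{2i}\cH^{i+j}(Z_{\lambda,\mu})\cong H^j(Y_\lambda,\Omega^i\otimes\cL_\lambda)_\mu .$$
The second part contains the main result. Let $\fX_\bl$ be the stack of semistable points of $\prod_aY_{\lambda_a}$ modulo $\Gd$. Its moduli space is the space of solutions of $A_1+\dots+A_n=0$ up to conjugation, where $A_a$ runs through the coadjoint orbit of $\lambda_a$ under a compact form of $\Gd$. For every type and every $\bl$ we show
$$\gr_{2i}\cH_G^{i+j}(\cP_\bl)\cong H^j(\fX_\bl,\Omega^i\otimes\cL).$$

This puts the existence problems compared by Kapovich, Leeb and Millson \cite{KLM} into one formula. Hermitian polygons exist if and only if $\fX_\bl$ is nonempty. Tensor invariants exist if and only if the group with $i=j=0$ is nonzero. Polygons in the building exist if and only if the group is nonzero for some $i,j$. Moreover, when $\fX_\bl$ is an orbifold, the coefficient of $(q-1)^{\operatorname{rank}G}$ in $h_\bl$ is $|W|$ times a topological Euler characteristic. In type $A_n$ this number is visibly positive, which gives another proof of the saturation theorem of Knutson and Tao \cite{KT}. We do not settle the saturation conjecture in type $E$; see Remark \ref{open}.

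Several ingredients are known. The expression of $P_\lambda$ as an Euler characteristic of twisted forms is a case of the Lefschetz formula, see \cite[Section 8]{MNS}, and Virk \cite{V} read $L_{\lambda,\mu}$ as a Hodge-Euler characteristic. Our main tools are the derived Satake correspondence of Bezrukavnikov and Finkelberg \cite{BF} and Teleman's quantization theorem \cite{T}. Proposition \ref{cell} is a spherical version of descriptions of costalks in \cite{ABG} and \cite{GR}, compare also \cite{AR}. Broer \cite{Br} used the Koszul complex to study twisted forms on flag varieties, and its relation to forms on a quotient stack appears in \cite{T} and \cite{BN}. What is new here is the identification of the individual homology groups and its consequences for Hall polynomials.

Section 2 fixes the notation and Section 3 states the facts about sheaves that we use. The varieties $Z_{\lambda,\mu}$ are treated in Section 4 and the polygons in Section 5. Section 6 draws the consequences, and Section 7 gives examples.

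\section{Basics}
Let $G$ be a split semisimple group of rank $r$ over $\Fq$, with Weyl group $W$ and positive roots $\phi^+$, and let $\rho$ be half their sum. We fix an isomorphism of $\kk=\overline{\mathbb Q}_\ell$ with $\mathbb C$. Let $\Gd\supset\Td$ be the dual group and its maximal torus over $\kk$, and let $\gd$ be the Lie algebra of $\Gd$. For a dominant coweight $\lambda$ of $G$ we denote by $V_\lambda$ the irreducible representation of $\Gd$ and by $\chi_\lambda$ its character. We put $t=q^{-1}$.

Let $S=\bigoplus_i S^i$ be the ring of polynomial functions on $\gd$. A \textbf{module} is a graded $\Gd$-equivariant $S$-module $M=\bigoplus_iM^i$, and $\ch M=\sum_it^i\ch M^i$. A \textbf{free module} is a finite sum of shifts of modules $V_\nu\otimes S$. As $\Gd$ is reductive, every finitely generated module that is projective over $S$ is free in this sense.

\subsection{Hall-Littlewood polynomials}
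With $W_\lambda$ the stabilizer of $\lambda$, we have
\begin{equation}\label{HL}
P_\lambda=\sum_{w\in W/W_\lambda}w\Big(x^\lambda\prod_{\alpha\in\phi^+,\ \langle\lambda,\alpha\rangle>0}\frac{1-tx^{-\check\alpha}}{1-x^{-\check\alpha}}\Big).
\end{equation}
The Kostka-Foulkes polynomials are defined by $\chi_\nu=\sum_\lambda K_{\nu,\lambda}(t)P_\lambda$. Put
$$D_\lambda(t)=(1-t)^r\sum_{w\in W_\lambda}t^{l(w)},\qquad D(t)=D_0(t).$$
Let $[f]$ be the multiplicity of the trivial character in $f$, and let the bar send $x^\mu$ to $x^{-\mu}$. By Weyl's integration formula, the orthogonality relations of \cite{Mac2} read
\begin{equation}\label{orth}
[P_\lambda\,\overline{P_\mu}\,\ch S]=\delta_{\lambda,\mu}/D_\lambda(t).
\end{equation}

\subsection{The affine Grassmannian}
Let $\Gr=G(\!(z)\!)/G[[z]]$, with base point $o$. The $G[[z]]$-orbit $\Gr^\lambda$ of $z^\lambda o$ has dimension $2\langle\lambda,\rho\rangle$. We write $\operatorname{dist}(go,g'o)=\lambda$ if $g^{-1}g'o\in\Gr^\lambda$. For any coweight $\mu$ let $S_\mu$ be the orbit of $z^\mu o$ under the loop group of the positive maximal unipotent subgroup.

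\begin{definition}
For dominant coweights $\lambda$ and $\bl=(\lambda_1,\dots,\lambda_n)$ put
\begin{align*}
Z_{\lambda,\mu}&=\Gr^\lambda\cap S_\mu,\\
\cP_\bl&=\{(x_0,\dots,x_n)\mid x_0=x_n=o,\ \operatorname{dist}(x_{a-1},x_a)=\lambda_a\}.
\end{align*}
We set $L_{\lambda,\mu}(q)=\#Z_{\lambda,\mu}(\Fq)$, and we call $h_\bl(q)=\#\cP_\bl(\Fq)$ the Hall polynomial of $\bl$.
\end{definition}

We always assume that $\lambda-\mu$, respectively $\sum_a\lambda_a$, lies in the coroot lattice, since otherwise the variety is empty. The integer $d$ denotes $\langle\lambda+\mu,\rho\rangle$ in the first case and $\langle\sum_a\lambda_a,\rho\rangle$ in the second. The usual structure constant of the spherical Hecke algebra is $h_{(\lambda,\mu,-w_0\nu)}(q)/\#\Gr^\nu(\Fq)$.

The Satake isomorphism sends the characteristic function of $\Gr^\lambda$ to $q^{\langle\lambda,\rho\rangle}P_\lambda$. So $q^{-d}h_\bl$ is the coefficient of $P_0$ in $\prod_aP_{\lambda_a}$, and (\ref{orth}) gives
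\begin{equation}\label{count}
h_\bl(q)=q^dD(t)\,[P_{\lambda_1}\cdots P_{\lambda_n}\ch S].
\end{equation}

Cohomology is $\ell$-adic and taken over $\overline{\mathbb F}_q$. With $\omega$ the dualizing complex, we put
$$\cH^m(Z_{\lambda,\mu})=H^{m-2d}(Z_{\lambda,\mu},\omega)(-d),\qquad \cH^m_G(\cP_\bl)=H_G^{m-2d}(\cP_\bl,\omega)(-d).$$
These are the ordinary and the equivariant Borel-Moore homology in degree $2d-m$, twisted so that the components of dimension $d$ have weight $0$. For a Frobenius module, $\gr_w$ is the sum of the generalized eigenspaces of weight $w$.

\subsection{Twisted forms}
Let $Y_\lambda$ be the closed $\Gd$-orbit in the space of lines in $V_\lambda^*$, and let $\cL_\lambda$ be the restriction of $\mathcal O(1)$. At the $\Td$-fixed point where $\cL_\lambda$ has weight $\lambda$, the cotangent weights are the $-\check\alpha$ with $\langle\lambda,\alpha\rangle>0$. The Lefschetz formula therefore turns (\ref{HL}) into
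\begin{equation}\label{lef}
P_\lambda=\sum_{i,j}(-1)^{i+j}t^i\ch H^j(Y_\lambda,\Omega^i\otimes\cL_\lambda).
\end{equation}

On any smooth $\Gd$-variety $Y$, contraction with the vector fields of the action defines a complex
$$C^i_Y=\big(\Omega^i_Y\to\Omega_Y^{i-1}\otimes S^1\to\dots\to\mathcal O_Y\otimes S^i\big)$$
in degrees $0,\dots,i$. It is the $i$th exterior power of the cotangent complex of the stack $[Y/\Gd]$. The sum
$$K_Y=\bigoplus_iC^i_Y[i]$$
is a complex of graded sheaves of free $S$-modules. It is the Koszul complex of the section of the tangent bundle of $Y$ over $\gd\times Y$ given by the action.

\begin{lemma}\label{koszul}
The complex $R\Gamma(Y_\lambda,K_{Y_\lambda}\otimes\cL_\lambda)$ has cohomology only in degree $0$. This cohomology $N_\lambda$ is a finitely generated torsion-free module with $N_\lambda^0=V_\lambda$ and $\ch N_\lambda=P_\lambda\ch S$. At a regular element of $\operatorname{Lie}\Td$, the map $V_\lambda\otimes S\to N_\lambda$ becomes the projection of $V_\lambda$ onto the sum of its extremal weight spaces.
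\end{lemma}
\begin{proof}
Since $Y_\lambda$ is homogeneous, the zero scheme $\tilde Y\subset\gd\times Y_\lambda$ of the section is a vector subbundle, and $K_{Y_\lambda}$ resolves its structure sheaf. So our complex is $R\Gamma(\tilde Y,\cL_\lambda)$. By adjunction the canonical bundle of $\tilde Y$ is trivial. The map $\tilde Y\to\gd$ is projective and $\cL_\lambda$ is relatively ample, so the relative Kodaira theorem kills the higher cohomology.

The module $N_\lambda$ is torsion-free because $\tilde Y$ is integral and dominates $\gd$. Its character follows from (\ref{lef}). Over the regular semisimple elements $\tilde Y\to\gd$ is finite and \'etale, and the fibre over a regular element of $\operatorname{Lie}\Td$ is the set of $\Td$-fixed points. This gives the last claim.
\end{proof}

\begin{definition}
Let $Y=\prod_aY_{\lambda_a}$ and $\cL=\boxtimes_a\cL_{\lambda_a}$, and let $Y^{ss}$ be the set of semistable points for $\cL$. We put $\fX_\bl=[Y^{ss}/\Gd]$ and
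\begin{align*}
H^j(\fX_\bl,\Omega^i\otimes\cL)&=\mathbb H^j(Y^{ss},C^i_Y\otimes\cL)^{\Gd},\\
\chi_t(\fX_\bl,\cL)&=\sum_{i,j}(-1)^{i+j}t^i\dim H^j(\fX_\bl,\Omega^i\otimes\cL).
\end{align*}
\end{definition}

If the stabilizers on $Y^{ss}$ are finite, then $C^i_Y$ resolves the usual bundle of $i$-forms on the orbifold $\fX_\bl$, and $\chi_t$ is Hirzebruch's twisted $\chi_y$-genus at $y=-t$. We need the following result of Teleman \cite[Section 7]{T}.

\begin{theorem}[Quantization theorem for forms]\label{teleman}
Let $Y$ be a smooth projective $\Gd$-variety with an ample equivariant line bundle $\cL$. Then the restriction
$$\mathbb H^j(Y,C_Y^i\otimes\cL)^{\Gd}\to\mathbb H^j(Y^{ss},C_Y^i\otimes\cL)^{\Gd}$$
is an isomorphism for all $i$ and $j$.
\end{theorem}

\section{Derived Satake correspondence}
This section collects the known facts about sheaves on $\Gr$, together with a first consequence.

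Let $\cD$ be the bounded constructible $G[[z]]$-equivariant derived category of $\Gr$ over $\overline{\mathbb F}_q$, and let $\cD_0$ be the corresponding category of mixed complexes over $\Fq$. Both carry the convolution $*$. We write $\Hom^m(F,F')=\Hom_\cD(F,F'[m])$. For objects of $\cD_0$ this is a Frobenius module, and every invariant element comes from a morphism in $\cD_0$ \cite[5.1.2]{BBD}.

Fix a square root of $q$. Let $\IC_\lambda$ be the intersection complex of the closure of $\Gr^\lambda$, normalized to have weight $0$. These objects generate $\cD$. For a representation $V$ of $\Gd$ let $\IC(V)$ be the corresponding perverse sheaf. With $j_\lambda$ the inclusion of $\Gr^\lambda$, put
$$\nabla_\lambda=Rj_{\lambda*}\kk\,[2\langle\lambda,\rho\rangle](\langle\lambda,\rho\rangle).$$

\begin{theorem}\label{facts}\
\begin{itemize}
\item[(i)] {\rm\cite[Theorems 4 and 5]{BF}} The groups $\Hom^m(\IC(V),\IC(V'))$ vanish for odd $m$, and
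$$\Hom^{2i}(\IC(V),\IC(V'))=\Hom_{\Gd}(V,V'\otimes S^i).$$
Composition and convolution of morphisms correspond to composition and tensor product of maps between free modules.
\item[(ii)] {\rm\cite{KL}, \cite{L}, \cite{Ka}} The stalk of $\IC_\nu$ at $z^\lambda o$ has cohomology only in the degrees $m=-2\langle\lambda,\rho\rangle-2i$ with $i\geq0$. This cohomology is pure of weight $m$, and its dimension is the coefficient of $t^i$ in $K_{\nu,\lambda}(t)$.
\item[(iii)] {\rm\cite{MV}, \cite{NP}} The group $H^m_c(S_\mu,\IC_\nu)$ vanishes unless $m=2\langle\mu,\rho\rangle$. In that degree it is pure of weight $m$ and has dimension $\dim(V_\nu)_\mu$.
\end{itemize}
\end{theorem}

In (i) we identify $\gd$ with its dual by the Killing form. The statement is formulated over $\mathbb C$ in \cite{BF}, and it passes to $\overline{\mathbb F}_q$ by the usual specialization, see \cite[Section 6]{BF}. It shows that $S^{\Gd}=\Hom^\bullet(\IC_0,\IC_0)=H^\bullet(BG)$. Since $\IC_0$ is the unit for convolution, multiplication by $S^{\Gd}$ corresponds to the natural action of $H^\bullet(BG)$.

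\begin{lemma}\label{parity}
The group $\Hom^m(\IC_\nu,\nabla_\lambda)$ vanishes for odd $m$ and is pure of weight $m$. The sum over all $m$ is free over $H^\bullet(BG)$, and
$$\sum_it^i\dim\Hom^{2i}(\IC_\nu,\nabla_\lambda)=K_{\nu,\lambda}(t)/D_\lambda(t).$$
The group $\Hom^m(\IC_\nu,\IC_\lambda)$ is also pure of weight $m$, and it surjects onto $\Hom^m(\IC_\nu,\nabla_\lambda)$.
\end{lemma}
\begin{proof}
By adjunction we may compute on the orbit $\Gr^\lambda$. The stabilizer of $z^\lambda o$ is connected, and its reductive quotient has Weyl group $W_\lambda$. So the equivariant cohomology of the orbit is even, pure and free over $H^\bullet(BG)$, with Poincar\'e series $1/D_\lambda(t)$. There is a spectral sequence that starts from its tensor product with the dual of the stalk of $\IC_\nu$. It degenerates by the parity in Theorem \ref{facts}(ii), and the claims on $\nabla_\lambda$ follow.

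Complete the natural map to a triangle $F\to\IC_\lambda\to\nabla_\lambda$. By the Verdier dual of Theorem \ref{facts}(ii), $F$ is an iterated extension of objects $\nabla_\kappa\otimes E[-2i]$, where $\kappa<\lambda$ and $E$ is a Frobenius module of weight $2i$. Hence $\Hom^m(\IC_\nu,F)$ is pure of weight $m$ and vanishes for odd $m$. The long exact sequence gives the remaining claims.
\end{proof}

\section{Cohomological Gaussent-Littelmann formula}
We first resolve $\nabla_\lambda$ by pure objects. Then we identify the resolution in terms of $Y_\lambda$ and read off the homology of $Z_{\lambda,\mu}$.

\subsection{Resolutions}
An object of $\cD_0$ is called \textbf{free} if it is pure of weight $0$ and is isomorphic in $\cD$ to a sum of objects $\IC_\nu[-2i]$. For any $F$ put
$$M(F)^i=\bigoplus_\nu V_\nu\otimes\Hom^{2i}(\IC_\nu,F).$$
By Theorem \ref{facts}(i), composition makes $M(F)$ a module. If $A$ and $B$ are free, then $M(A)$ is a free module, $\Hom_\cD(A,F)=\Hom(M(A),M(F))$, the object $A*B$ is free, and $M(A*B)=M(A)\otimes_SM(B)$.

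\begin{definition}
A resolution of $F\in\cD_0$ is a finite increasing filtration of $F$ with graded pieces $A_k[k]$, $k\geq0$, where all $A_k$ are free. We denote by $A_\bullet$ the complex formed by the boundary maps $A_k\to A_{k-1}$.
\end{definition}

This is a special case of a weight complex in the sense of \cite{Bo}. Filtrations are understood in the filtered derived category or in the stable $\infty$-category. Convolution is exact in each variable. So resolutions of $F$ and $F'$ give a resolution of $F*F'$, whose complex is the total complex of $A_\bullet*A'_\bullet$.

\begin{lemma}\label{resolve}
The object $\nabla_\lambda$ has a resolution such that $M(A_\bullet)$ is a free resolution of $M(\nabla_\lambda)$.
\end{lemma}
\begin{proof}
Call $F\in\cD_0$ even if $M(F)$ is finitely generated and every $\Hom^m(\IC_\nu,F)$ is pure of weight $m$ and zero for odd $m$. By Lemma \ref{parity}, free objects and $\nabla_\lambda$ are even.

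Let $F$ be even, with $M(F)$ generated in degrees at most $i_0$. The object
$$A=\bigoplus_{\nu,\ i\leq i_0}\IC_\nu\otimes\Hom^{2i}(\IC_\nu,F)[-2i]$$
is free. The evaluation $A\to F$ is Frobenius invariant, so it can be completed to a triangle $F'\to A\to F$ in $\cD_0$. As $M(A)\to M(F)$ is surjective, $F'$ is even and $M(F')$ is the kernel.

Starting from $F_0=\nabla_\lambda$ we obtain triangles $F_{k+1}\to A_k\to F_k$. By Hilbert's syzygy theorem some $M(F_s)$ is free. Then $A_s$ has a summand $A'$ in $\cD$ such that $M(A')\to M(F_s)$ is an isomorphism. The cone of $A'\to F_s$ receives no nonzero map from any shift of any $\IC_\nu$, so it vanishes. Thus $A_s\to F_s$ splits in $\cD$. The perverse cohomology sheaves of $F_s$ are then quotients of those of $A_s$, so $F_s$ is free. We replace $A_s$ by $F_s$ and $F_{s+1}$ by $0$. The fibres of the maps $F_0\to F_{k+1}[k+1]$ form the required filtration.
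\end{proof}

A linear cohomological functor $H^\bullet$ from $\cD$ to graded vector spaces is called \textbf{pure} if it is compatible with Frobenius and every $H^m(\IC_\nu)$ is pure of weight $m$.

\begin{lemma}\label{degenerate}
If $H^\bullet$ is pure and $F$ has a resolution, then $\gr_wH^m(F)$ is the homology of the complex $H^w(A_\bullet)$ in degree $w-m$.
\end{lemma}
\begin{proof}
For a free object $A$, the perverse filtration shows that $H^m(A)$ is pure of weight $m$. The resolution gives a spectral sequence converging to $H^m(F)$. Its first page has the terms $H^m(A_k[k])=H^{m+k}(A_k)$, of weight $m+k$. The differential $d_s$ leads from the position $(k,m)$ to the position $(k-s,m+1)$, where the weight is $m+k+1-s$. Hence $d_s=0$ for $s\geq2$, and the weight determines $k$.
\end{proof}

\subsection{The module of an orbit}
\begin{proposition}\label{cell}
The modules $M(\nabla_\lambda)$ and $N_\lambda$ are isomorphic.
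\end{proposition}
\begin{proof}
Put $M=M(\nabla_\lambda)$. By Lemma \ref{parity} it is a quotient of $M(\IC_\lambda)=V_\lambda\otimes S$.

\textbf{Step 1: $\ch M=\ch N_\lambda$.} By Lemma \ref{koszul} and (\ref{orth}), the graded multiplicity of $V_\nu$ in $N_\lambda$ is $[P_\lambda\overline{\chi_\nu}\ch S]=K_{\nu,\lambda}/D_\lambda$. By Lemma \ref{parity} it is the same in $M$.

\textbf{Step 2: $M$ is torsion-free.} The annihilator of the torsion submodule is a nonzero $\Gd$-stable ideal. Its zero set misses some regular semisimple orbit. That orbit is closed, so the ideal contains a nonzero invariant. But $M$ is free over $S^{\Gd}$ by Lemma \ref{parity}.

\textbf{Step 3: the generic fibre.} Let $x\in\operatorname{Lie}\Td$ be regular. The fibre of $\gd\to\gd/\!/\Gd$ through $x$ is the reduced orbit $\Gd/\Td$. So the fibre of the free $S^{\Gd}$-module $\Hom_{\Gd}(V_\nu,M)$ at the image of $x$ is $\Hom_{\Td}(V_\nu,M_x)$. Its dimension is the rank of that module, namely
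$$\lim_{t\to1}K_{\nu,\lambda}(t)D(t)/D_\lambda(t)=K_{\nu,\lambda}(1)\,|W\lambda|.$$
Now $M_x$ is a quotient of the $\Td$-module $V_\lambda$. The dimension is $0$ for all $\nu<\lambda$, so $M_x$ has only extremal weights. It is $|W\lambda|$ for $\nu=\lambda$, so all of them occur.

By Step 3 and Lemma \ref{koszul}, the maps from $V_\lambda\otimes S$ to $M$ and to $N_\lambda$ have the same kernel over a dense open subset of $\gd$. Both targets are torsion-free, so the kernels are equal. Hence $M$ embeds into $N_\lambda$, and by Step 1 the embedding is onto.
\end{proof}

\subsection{Cohomological formula}
\begin{theorem}\label{mainA}
The homology of $Z_{\lambda,\mu}$ has only even weights, and for all integers $i,j$
$$\gr_{2i}\cH^{i+j}(Z_{\lambda,\mu})\cong H^j(Y_\lambda,\Omega^i\otimes\cL_\lambda)_\mu.$$
\end{theorem}
\begin{proof}
Let $\iota$ be the inclusion of $S_\mu$ and put
$$H^m(F)=H^{m-2\langle\mu,\rho\rangle}(S_\mu,\iota^!F)(-\langle\mu,\rho\rangle).$$
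The orbit $\Gr^\lambda$ is smooth, so $\nabla_\lambda=Rj_{\lambda*}\omega[-2\langle\lambda,\rho\rangle](-\langle\lambda,\rho\rangle)$. Base change gives $H^m(\nabla_\lambda)=\cH^m(Z_{\lambda,\mu})$.

By the Verdier dual of Theorem \ref{facts}(iii), the functor $H^\bullet$ is pure and $H^\bullet(\IC(V))$ is concentrated in degree $0$. Since representations of $\Gd$ are semisimple, the functor $V\mapsto H^0(\IC(V))$ is isomorphic to $V\mapsto V_\mu$. Morphisms of positive degree between the $\IC_\nu$ induce zero. Hence for free $A$ the odd groups $H^m(A)$ vanish, and there is a natural isomorphism
$$H^{2i}(A)\cong(M(A)\otimes_S\kk)^i_\mu .$$
By Lemmas \ref{resolve} and \ref{degenerate} and Proposition \ref{cell}, odd weights do not occur and
$$\gr_{2i}\cH^{i+j}(Z_{\lambda,\mu})\cong\operatorname{Tor}^S_{i-j}(N_\lambda,\kk)^i_\mu .$$
The differential of $K_{Y_\lambda}\otimes_S\kk$ is zero. So by Lemma \ref{koszul} the part of degree $i$ of $N_\lambda\otimes^L_S\kk$ is $R\Gamma(Y_\lambda,\Omega^i\otimes\cL_\lambda)[i]$. Its homology in degree $i-j$ is $H^j(Y_\lambda,\Omega^i\otimes\cL_\lambda)$.
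\end{proof}

\begin{corollary}
We have $\cH^m(Z_{\lambda,\mu})=0$ for $m>\dim Y_\lambda$. For fixed $\lambda$, all large $N$ and all $\mu$,
$$L_{N\lambda,\mu}(q)=\sum_m(-1)^m\dim\cH^m(Z_{N\lambda,\mu})\,q^{\langle N\lambda+\mu,\rho\rangle-m}.$$
In this range the Gaussent-Littelmann formula therefore computes all Borel-Moore Betti numbers.
\end{corollary}
\begin{proof}
The first claim is the Akizuki-Nakano vanishing theorem on $Y_\lambda$. The second follows from Serre vanishing and (\ref{lef}).
\end{proof}

\section{Hall polynomials}
We now apply the same resolutions to a convolution product.

\begin{theorem}\label{mainB}
For every tuple $\bl$ the equivariant homology of $\cP_\bl$ has only even weights, and for all integers $i,j$
$$\gr_{2i}\cH_G^{i+j}(\cP_\bl)\cong H^j(\fX_\bl,\Omega^i\otimes\cL).$$
These groups vanish unless $0\leq j\leq i$. The Hall polynomial is
\begin{equation}\label{genus}
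h_\bl(q)=q^d\,D(t)\,\chi_t(\fX_\bl,\cL).
\end{equation}
\end{theorem}
\begin{proof}
Put $F=\nabla_{\lambda_1}*\dots*\nabla_{\lambda_n}$ and $H^m=\Hom^m(\IC_0,-)$. This functor is pure by Lemma \ref{parity}. We compute $H^m(F)$ in two ways.

\textbf{Step 1: the building.} Let $U$ be the variety of chains $(o=x_0,x_1,\dots,x_n)$ with side lengths $\lambda_a$, and let $p:U\to\Gr$ send a chain to its endpoint. Then $U$ is smooth of dimension $2d$ and $p^{-1}(o)=\cP_\bl$. By the K\"unneth formula $F=Rp_*\omega_U[-2d](-d)$. The group $H^m(F)$ is the equivariant cohomology of the costalk of $F$ at $o$. So base change gives $H^m(F)=\cH^m_G(\cP_\bl)$.

\textbf{Step 2: the flag varieties.} Convolve the resolutions of Lemma \ref{resolve}. By Proposition \ref{cell} we get a resolution $B_\bullet$ of $F$ such that $M(B_\bullet)$ represents
$$N_{\lambda_1}\otimes^L_S\dots\otimes^L_SN_{\lambda_n}.$$
The external tensor product of the complexes $K_{Y_{\lambda_a}}$ over $S$ is $K_Y$. By Lemma \ref{koszul} and the K\"unneth formula, $M(B_\bullet)$ therefore represents $R\Gamma(Y,K_Y\otimes\cL)$. Its part of degree $i$ is $R\Gamma(Y,C_Y^i\otimes\cL)[i]$.

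For free $B$ the odd groups $H^m(B)$ vanish and $H^{2i}(B)=(M(B)^i)^{\Gd}$. By Lemma \ref{degenerate}, $H^m(F)$ has only even weights and
$$\gr_{2i}H^{i+j}(F)\cong H_{i-j}\big(M(B_\bullet)^i\big)^{\Gd}\cong\mathbb H^j(Y,C^i_Y\otimes\cL)^{\Gd}.$$
The middle term vanishes for $j>i$ and the last one for $j<0$. By Theorem \ref{teleman} we may replace $Y$ by $Y^{ss}$.

\textbf{Step 3: the point count.} By the definition of $C_Y^i$ and (\ref{lef}),
$$\sum_{i,j}(-1)^{i+j}t^i\ch\mathbb H^j(Y,C_Y^i\otimes\cL)=P_{\lambda_1}\cdots P_{\lambda_n}\ch S.$$
Taking invariants, Theorem \ref{teleman} and (\ref{count}) yield (\ref{genus}).
\end{proof}

\begin{corollary}\label{criterion}
The polynomial $h_\bl$ is nonzero if and only if $H^j(\fX_\bl,\Omega^i\otimes\cL)\neq0$ for some $i$ and $j$.
\end{corollary}
\begin{proof}
One direction is (\ref{genus}). If one of the groups is nonzero, then $\cP_\bl$ has nonzero homology. So it has a point over some finite extension of $\Fq$.
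\end{proof}

\begin{remark}
The corollary is stronger than (\ref{genus}), because it excludes complete cancellation in $\chi_t$. It contains two theorems of \cite{KLM}. If $V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n}$ has invariants, then $h_\bl\neq0$; see also \cite{H}. If $h_\bl\neq0$, then $Y^{ss}$ is nonempty.
\end{remark}

\section{Comparison of the polygon spaces}
In this section we transfer properties of $\fX=\fX_\bl$ to the Hall polynomial.

We call $\bl$ \textbf{stable} if $Y^{ss}$ is nonempty and all its stabilizers are finite. Then $\fX$ is a smooth proper Deligne-Mumford stack of dimension $\delta=\dim Y-\dim\Gd$, with projective moduli space $X=Y^{ss}/\Gd$. Let $X_\cL\subset X$ be the set of points whose stabilizer acts trivially on the fibre of $\cL$. We write $e$ for the topological Euler characteristic.

By Kirwan's theorem \cite{Ki}, $H^\bullet(X,\mathbb Q)$ is a quotient of $H^\bullet_{\Gd}(Y,\mathbb Q)$. It is therefore spanned by classes of type $(i,i)$, and $e(X)>0$.

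\begin{theorem}\label{stable}
Let $\bl$ be stable.
\begin{itemize}
\item[(i)] We have $\cH_G^m(\cP_\bl)=0$ for $m>\delta$, and $\chi_t(\fX,\cL)$ is a polynomial of degree at most $\delta$.
\item[(ii)] The expansion of the Hall polynomial at $q=1$ is
$$h_\bl(q)=|W|\,e(X_\cL)\,(q-1)^r+O\big((q-1)^{r+1}\big).$$
\item[(iii)] There is a quasi-polynomial $Q(N,t)$ in $N$ such that $h_{N\bl}(q)=q^{Nd}D(t)Q(N,t)$ for all $N\geq1$. It satisfies
$$Q(-N,t)=t^\delta Q(N,t^{-1}),\qquad Q(0,t)=\sum_it^i\dim H^{2i}(X,\mathbb Q).$$
\item[(iv)] For all large $N$, we have $h_{N\bl}\neq0$ if and only if $V_{N\lambda_1}\otimes\dots\otimes V_{N\lambda_n}$ has a nonzero invariant.
\end{itemize}
\end{theorem}
\begin{proof}
For (i): We have $\Omega^i_\fX=0$ for $i>\delta$. The Akizuki-Nakano theorem, whose proof by harmonic forms applies to orbifolds, gives $H^j(\fX,\Omega^i\otimes\cL)=0$ for $i+j>\delta$. Now use Theorem \ref{mainB}.

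For (ii): By (\ref{genus}) we have to show that $\chi_1(\fX,\cL)=e(X_\cL)$. The Riemann-Roch theorem for orbifolds \cite{Kw}, \cite{To} says that
$$\chi(\fX,E)=\sum_Z\int_Z\frac{\ch_g(E)\operatorname{td}(Z)}{\ch_g(\Lambda_{-1}\mathcal N_Z^*)}.$$
Here $Z$ runs through the components of the inertia stack, $g$ is the tautological automorphism, $\mathcal N_Z$ is the normal bundle, and $\ch_g$ is the Chern character weighted by the eigenvalues of $g$.

Take $E=\Lambda_{-1}\Omega^1_\fX\otimes\cL$. The denominator cancels, and $\ch(\Lambda_{-1}\Omega_Z^1)\operatorname{td}(Z)$ is the Euler class of $Z$. By the Gauss-Bonnet theorem for orbifolds, the contribution of $Z$ is its orbifold Euler characteristic times the scalar by which $g$ acts on $\cL$.

Stratify $X$ so that the stabilizer $\Gamma$ and its character $\psi$ on $\cL$ are constant along the strata, up to isomorphism. The inertia stack over a point of a stratum $X'$ is $[\Gamma/\Gamma]$. So this stratum contributes
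$$e(X')\,\frac1{|\Gamma|}\sum_{g\in\Gamma}\psi(g),$$
which is $e(X')$ if $\psi$ is trivial and $0$ otherwise. The sum over the strata is $e(X_\cL)$.

For (iii): Replacing $\bl$ by $N\bl$ does not change $\fX$ and replaces $\cL$ by $\cL^N$. Put $Q(N,t)=\chi_t(\fX,\cL^N)$ for all $N\in\mathbb Z$. By the Riemann-Roch formula this is a quasi-polynomial. Serre duality gives
$$\chi(\fX,\Omega^i\otimes\cL^{-N})=(-1)^\delta\chi(\fX,\Omega^{\delta-i}\otimes\cL^N),$$
which is the first identity. The second follows from the Hodge decomposition and Kirwan's theorem.

For (iv): Let $\pi:\fX\to X$ be the projection; the functor $\pi_*$ is exact. The generic stabilizer acts trivially on $\Omega_\fX^i$. If it acts nontrivially on $\cL^N$, the torsion-free sheaves $\pi_*(\Omega^i\otimes\cL^N)$ are generically zero and hence zero. Then both sides vanish. Otherwise $\pi_*\cL^N\neq0$. Some power of $\cL$ descends to an ample bundle on $X$, so $\pi_*\cL^N$ has sections when $N$ is large. Then both sides are nonzero, by Corollary \ref{criterion}.
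\end{proof}

Part (ii) leads to a nonvanishing statement that does not need stability.

\begin{theorem}\label{descent}
Suppose that $Y^{ss}$ is nonempty and that the stabilizer of every semistable point acts trivially on the fibre of $\cL$. Then $h_\bl\neq0$.
\end{theorem}
\begin{proof}
We use induction on $r$, the case $r=0$ being trivial.

\textbf{Case 1: $\bl$ is stable.} Then $X_\cL=X$ and $e(X)>0$, so Theorem \ref{stable}(ii) applies.

\textbf{Case 2: $\bl$ is not stable.} Some closed orbit in $Y^{ss}$ has an infinite stabilizer, which is reductive. So some $y\in Y^{ss}$ is fixed by a nontrivial torus $A\subset\Td$. The centralizer $\check H$ of $A$ is dual to a proper Levi subgroup $H$ of $G$. The component $Y'$ of $Y^A$ through $y$ is a product of flag varieties of $\check H$. On it, $\cL$ is given by weights $\lambda_a'\in W\lambda_a$ that are dominant for $\check H$.

The centre of $\check H$ fixes $y$, so it acts trivially on $\cL|_{Y'}$. This means that $\sum_a\lambda'_a$ lies in the coroot lattice of $H$. By Luna's theorem \cite{Lu}, a point of $Y'$ is semistable for $\check H$ if and only if it is semistable for $\Gd$. Thus the hypothesis holds for the adjoint group of $H$ and the images of the $\lambda_a'$.

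By induction there is a closed polygon for that group over $\overline{\mathbb F}_q$. Lift it to a chain in the affine Grassmannian of $H$ that starts at $o$ and has side lengths $\lambda'_a$. The endpoint lies in the neutral component and maps to the base point, so it equals $o$. Viewed in $\Gr$, the chain is a point of $\cP_\bl$.
\end{proof}

\begin{corollary}[Knutson-Tao \cite{KT}]
Let $\Gd=SL_m$ and let $\lambda+\mu+\nu$ lie in its root lattice. If $V_{N\lambda}\otimes V_{N\mu}\otimes V_{N\nu}$ has invariants for some $N\geq1$, then so does $V_\lambda\otimes V_\mu\otimes V_\nu$.
\end{corollary}
\begin{proof}
The bundle $\cL$ is $PGL_m$-equivariant and $Y^{ss}\neq\emptyset$. The stabilizer in $GL_m$ of a tuple of flags is the group of units of an algebra, so the stabilizers in $PGL_m$ are connected. At a semistable point the stabilizer acts trivially on a power of $\cL$, hence on $\cL$. Theorem \ref{descent} gives $h_{(\lambda,\mu,\nu)}\neq0$. In this type the Hall polynomial vanishes whenever the Littlewood-Richardson coefficient does \cite[II.4.3]{Mac1}.
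\end{proof}

\begin{remark}\label{open}
The last step of this proof is the one used in \cite{KLM}, where the triangle comes from a fixed point theorem instead of an Euler characteristic. Saturation is conjectured for all simply laced groups, and a proof for $\mathrm{Spin}(2m)$ is given in \cite{O}. By \cite{S} the polynomial $h_\bl$ has nonnegative coefficients in $q-1$, so Theorem \ref{stable}(ii) shows that $e(X_\cL)\geq0$ in every type. We do not know whether the inequality is always strict in simply laced type.
\end{remark}

\section{Examples}
The types refer to the group $\Gd$.

\subsection{Type $A_1$}
Let $\lambda_1=\dots=\lambda_5$ be the positive coroot, so that $d=5$. Then $h_\bl$ counts the pentagons with sides of length $2$ and a given first vertex in the $(q+1)$-regular tree. The space $X=(\mathbb P^1)^5/\!/SL_2$ is the del Pezzo surface of degree $5$, and $\cL$ is its anticanonical bundle. The Euler characteristics of $\Omega^i\otimes\cL$ for $i=0,1,2$ are $6,0,1$. Hence
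$$h_\bl(q)=q^5(1-t^2)(6+t^2)=6q^5-5q^3-q.$$
The derivative at $q=1$ is $14=|W|\,e(X)$.

\subsection{Type $A_2$}
Let $\lambda$ be the highest coroot and $\mu=0$. The two tableaux contribute $q^2-1$ and $q(q-1)$ to $L_{\lambda,0}(q)=2q^2-q-1$; the first is computed in \cite{Kl}. The variety $Z_{\lambda,0}$ consists of two affine planes meeting in a line, with the origin removed. So $\cH^0,\cH^1,\cH^3$ have dimensions $2,1,1$ and weights $0,2,4$. They correspond to
$$H^0(\cL_\lambda)=\mathfrak{sl}_3,\qquad H^0(\Omega^1\otimes\cL_\lambda)=\kk,\qquad H^1(\Omega^2\otimes\cL_\lambda)=\kk .$$
The missing origin thus accounts for the failure of Bott vanishing on $Y_\lambda$.

For a stable triple of regular weights we have $X=\mathbb P^1$ and $\cL=\mathcal O(c-1)$, where $c$ is the Littlewood-Richardson coefficient. Therefore
$$h_\bl(q)=q^d(1-t^2)(1-t^3)\big(c-(c-2)t\big),$$
and the only nonzero groups are $\cH^0_G$ and $\cH^1_G$, of dimensions $c$ and $c-2$.

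\subsection{Type $B_2$}
Let $\Gd=SO_5$ and $\bl=(\epsilon_1,\epsilon_1,\epsilon_1)$, so that $d=6$. Three isotropic lines are semistable if and only if no two of them are orthogonal. Such triples form one orbit, and the stabilizer $O_2$ acts on $\cL$ by the determinant. So $\fX=BO_2$ and $\Omega^i=\det^i[-i]$. The group $H^j(\fX,\Omega^i\otimes\cL)$ is $\kk$ if $i=j$ is odd, and zero otherwise. Hence
$$h_\bl(q)=q^6(1-t^2)(1-t^4)\frac t{1-t^2}=q^5-q,$$
although there is no tensor invariant. This example is from \cite{KLM}. Here it is explained by a twisted $1$-form.

Now let $\bl=(a\epsilon_1,\,b\epsilon_1,\,\nu_1\epsilon_1+\nu_2\epsilon_2)$ with $\nu_2>0$, $|a-b|<\nu_1-\nu_2$ and $\nu_1+\nu_2<a+b$. A point of $Y$ consists of isotropic lines $\langle v_1\rangle,\langle v_2\rangle$ and an isotropic flag $\langle v_3\rangle\subset\langle v_3,v_4\rangle$. Consider the four invariants
$$(v_1,v_2),\quad(v_1,v_3),\quad(v_2,v_3),\quad(v_1\wedge v_2,v_3\wedge v_4).$$
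By Witt's theorem the points where none of them vanishes form an open orbit. Its stabilizer is $\{\pm1\}$, acting on the span of the $v_i$. The inequalities say that $2\bl$ is the weight of a monomial involving all four invariants, so this orbit is $Y^{ss}$. The element $-1$ acts on $\cL$ by $(-1)^{a+b+\nu_1+\nu_2}$. Therefore
$$h_\bl(q)=\begin{cases}q^d(1-t^2)(1-t^4)&\text{if $a+b+\nu_1+\nu_2$ is even,}\\0&\text{otherwise.}\end{cases}$$
In particular, the hypothesis on stabilizers in Theorem \ref{descent} cannot be dropped.

\end{document}
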